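\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,thmtools,thm-restate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Po}{\mathcal P}
\newcommand{\Gr}{\mathsf G}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Simple root growth of subgroups of Hitchin groups]{Simple root growth of subgroups of Hitchin groups: amenability and recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A cover of a closed hyperbolic surface has critical exponent one exactly when it is amenable, and has ergodic geodesic flow exactly when it is recurrent. We prove both statements for every simple root of a Hitchin representation, and for Lebesgue measure on the boundary of a strictly convex divisible domain of any dimension. The subgroups considered are arbitrary. Their Poincar\'e series are comparable, with uniform constants, to the Green functions of their Schreier graphs.

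The lengths involved are not symmetric, and for general Anosov groups such statements are known to fail. We show that they hold if and only if the Patterson--Sullivan measure has no drift in homology, and that a contact form forces this drift to vanish when the limit set and its dual are tangent to the Anosov flags.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Ga$ be the fundamental group of a closed hyperbolic surface and let $H<\Ga$ be any subgroup. Two classical theorems read the growth of $H$ off its Schreier graph $\Ga/H$. By Brooks's theorem \cite{Br,CDS}, the critical exponent of $H$ equals $1$ if and only if $H$ is \emph{coamenable}, that is, $\ell^\infty(\Ga/H)$ carries a $\Ga$-invariant mean. By the Hopf--Tsuji--Sullivan theorem \cite{Su}, the Poincar\'e series of $H$ diverges at $1$ if and only if $\Ga/H$ is recurrent. This paper extends both theorems to Hitchin representations and to convex projective manifolds.

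For $g\in\PGL_d(\R)$, let $\mu(g)=(\mu_1\ge\dots\ge\mu_d)$ be the logarithms of the singular values of a representative of determinant $\pm1$. Write
\[
\alpha_k=\mu_k-\mu_{k+1},\qquad \omega_k=\mu_1+\dots+\mu_k
\]
for the simple roots and the fundamental weights. Given a representation $\rho$ of $\Ga$ and a linear form $\varphi$, set
\[
\Po_{H,\varphi}(s)=\sum_{h\in H}e^{-s\varphi(\mu(\rho(h)))},
\]
and let $\delta_{H,\varphi}$ be the abscissa of convergence.

Potrie and Sambarino \cite{PS} proved that $\delta_{\Ga,\alpha_k}=1$ for every Hitchin representation and every $k$. For a Hitchin representation of a geometrically finite Fuchsian group, this exponent equals $1$ only if the group is a lattice \cite{CZZ1}; Yao \cite{Y} extended this to $\Theta$-positive representations. These results decide the equality $\delta_{H,\alpha_k}=1$ for finitely generated $H$. They leave open the infinitely generated case, beginning with $H=[\Ga,\Ga]$.

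The difficulty is that inversion exchanges $\alpha_k$ and $\alpha_{d-k}$. Glorieux and Tapie \cite{GT} stated that coamenable normal subgroups keep the exponent of every positive linear form. Dey, Oh and Tsouvalas \cite{DOT} found counterexamples among Borel Anosov Schottky groups, and showed that one can in general guarantee the exponent of the symmetrized form. For a Zariski dense Hitchin group and $2k\ne d$, their lower bound is the exponent of $\frac12(\alpha_k+\alpha_{d-k})$, which is strictly less than $1$ \cite{CZZ2}.

\subsection*{Amenability and simple root exponents}
Our first result says that no growth is lost.

\begin{restatable}{theorem}{Amen}\label{t:amen}
Let $\rho:\Ga\to\PGL_d(\R)$, $d\ge3$, be a Hitchin representation of a closed surface group, and let $\alpha$ be a simple root. For every subgroup $H<\Ga$,
\[
\delta_{H,\alpha}=1\quad\text{if and only if}\quad H\text{ is coamenable in }\Ga .
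\]
\end{restatable}

By \cite{CZZ1}, the exponent $\delta_{H,\alpha_k}$ is the Hausdorff dimension of the conical limit set of $H$ in the Grassmannian of $k$-planes. So this set has full dimension in the limit curve precisely for coamenable $H$.

\subsection*{Recurrence and Lebesgue measure}
Fix a finite symmetric generating set $S$ of $\Ga$. Let $p_n(H)$ be the probability that simple random walk on $\Ga$, started at the identity, lies in $H$ at time $n$. Put
\[
\Gr_H(\e)=\sum_{n\ge0}(1+\e)^{-n-1}p_n(H).
\]
The Schreier graph is recurrent when $\Gr_H(0)=\infty$.

\begin{restatable}{theorem}{Green}\label{t:green}
Let $\rho$ and $\alpha$ be as in Theorem \ref{t:amen}. There is $C\ge1$ such that, for all subgroups $H<\Ga$ and all $0<\e\le1$,
\[
C^{-1}\Gr_H(\e)\le\Po_{H,\alpha}(1+\e)\le C\,\Gr_H(\e).
\]
In particular, $\Po_{H,\alpha}(1)=\infty$ if and only if $\Ga/H$ is recurrent.
\end{restatable}

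Thus divergence at exponent one depends neither on the root nor on the point of the Hitchin component. There is a parallel result in every dimension.

\begin{restatable}{theorem}{Convex}\label{t:convex}
Let $\Ga\backslash\Omega$ be a closed strictly convex projective manifold of dimension $n\ge2$. The conclusions of Theorems \ref{t:amen} and \ref{t:green} hold for its holonomy, with $\alpha$ replaced by $n\mu_1+\mu_{n+1}$.
\end{restatable}

Both settings come with two $C^1$ manifolds $\Lambda$ and $\Lambda^*$ parametrized by $\partial\Ga$. For the root $\alpha_k$ they are the limit curves in the Grassmannians of $k$-planes and $(d-k)$-planes. In Theorem \ref{t:convex} they are $\partial\Omega$ and the boundary of the dual domain.

\begin{restatable}{corollary}{Leb}\label{c:leb}
In either setting, let $H<\Ga$. If $\Ga/H$ is recurrent, then Lebesgue almost every point of $\Lambda$ is a conical limit point of $H$, and $H$ acts ergodically on $\Lambda^*\times\Lambda$ for Lebesgue measure. If $\Ga/H$ is transient, then the conical limit set of $H$ is Lebesgue null in $\Lambda$.
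\end{restatable}

Recurrence of $\Ga/H$ is equivalent to recurrence of Brownian motion on the corresponding cover, for the lift of any Riemannian metric \cite{Ka}. Hence almost every Hilbert geodesic ray in $H\backslash\Omega$ returns infinitely often to a compact set if and only if Brownian motion does. For $\Z^r$-covers this happens exactly when $r\le2$, as in Rees's theorem for hyperbolic manifolds \cite{Re}.

\subsection*{The obstruction and its vanishing}
We deduce these results from two general theorems. Let $\Ga$ be a torsion-free non-elementary hyperbolic group, and let $\theta\subset\{1,\dots,d-1\}$ be nonempty and invariant under $k\mapsto d-k$. A representation $\rho:\Ga\to\PGL_d(\R)$ is \emph{$\theta$-Anosov} if $\alpha_k(\mu(\rho(\ga)))\ge c|\ga|-C$ for all $k\in\theta$ and $\ga\in\Ga$, with $c>0$. It then has limit maps $\zeta^k$, $k\in\theta$, from $\partial\Ga$ to the Grassmannians \cite{La,GW,BPS}. A form $\varphi$ in the span of $\{\omega_k:k\in\theta\}$ is \emph{positive} if it satisfies a lower bound of the same kind.

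A positive form has a Patterson--Sullivan measure on $\partial\Ga$. We call $\varphi$ \emph{centered} if, for every homomorphism $\chi:\Ga\to\R$ and almost every $\eta\in\partial\Ga$, we have $\chi(\ga_n)=o(n)$ along geodesic rays $(\ga_n)$ converging to $\eta$.

\begin{restatable}{theorem}{Criterion}\label{t:crit}
Let $\rho$ be $\theta$-Anosov and let $\varphi$ be positive, scaled so that $\delta_{\Ga,\varphi}=1$. The following are equivalent.
\begin{enumerate}
\item $\varphi$ is centered.
\item $\delta_{N,\varphi}=1$ for the kernel $N$ of every surjection $\Ga\to\Z$.
\item For every $H<\Ga$, we have $\delta_{H,\varphi}=1$ if and only if $H$ is coamenable.
\item $\Po_{H,\varphi}(1+\e)\asymp\Gr_H(\e)$, uniformly over $H<\Ga$ and $0<\e\le1$.
\end{enumerate}
\end{restatable}

Write $\zeta_*^k$ for the limit maps of the contragredient representation. For $2\le q\le d-1$, call $\rho$ \emph{$q$-smooth} if it is $\{1,q,d-q,d-1\}$-Anosov and the images of $\zeta^1$ and $\zeta^1_*$ are $C^1$ submanifolds of dimension $q-1$, tangent at each point to $\mathbb P(\zeta^q)$ and $\mathbb P(\zeta^q_*)$ respectively.

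\begin{restatable}{theorem}{Smooth}\label{t:smooth}
If $\rho$ is $q$-smooth, then the form $J=q\omega_1-\omega_q$ has $\delta_{\Ga,J}=1$ and is centered.
\end{restatable}

\subsection*{The role of the smoothness hypothesis}
The Anosov property alone does not suffice. In the model Schottky groups of \cite[Section 6]{DOT}, the first simple root is a hyperbolic length plus a small character, and the pressure lemma proved there shows that its exponent drops on the kernel of that character.

The drift in the definition of a centered form is Schwartzman's asymptotic cycle \cite{Sc}. Its role for abelian covers of Anosov flows goes back to Sharp \cite{Sh}, and Dougall and Sharp \cite{DS} reduced the growth of closed orbits in regular amenable covers to the abelian case. Amenability criteria for symmetric potentials and distances are due to Stadlbauer \cite{St} and to Coulon, Dal'Bo and Sambusetti \cite{CDS}. Theorem \ref{t:crit} assumes neither symmetry nor normality, and it also decides recurrence.

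The equality $\delta_{\Ga,J}=1$ is known in our two settings \cite{PS,FK}. So is the description of the invariant current by Lebesgue measures, given in \cite{BCLS2} for the first root of a Hitchin representation and in \cite{FK} for convex projective manifolds. The new assertion of Theorem \ref{t:smooth} is that $J$ is centered. We do not determine which other forms are centered on the Hitchin component, and we do not treat representations of infinite type surfaces that fail to extend to a closed surface.

\subsection*{Ideas of the proofs}
A Markov coding turns the Poincar\'e series of $H$ into a matrix coefficient of the resolvent of a transfer operator with values in $\ell^2(\Ga/H)$. An energy identity shows that the resolvent is close to a constant vector, with an error controlled by this same coefficient. The constant vector sees only the one-step distribution of the coding. When the drift vanishes, that distribution differs from the identity by an element of the square of the augmentation ideal. This gives the sector condition familiar from centered random walks \cite{Al,Ma}, and hence the comparison with $\Gr_H$.

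For coamenable $H$, we average the logarithmic distortion of a Poincar\'e series with an invariant mean, as in \cite{Ro} and \cite[Section 4]{DOT}. A drop in the exponent would produce a character whose twisted Poincar\'e series converges at $1$. Jensen's inequality excludes this when the drift is zero.

Finally, the flow space of a $q$-smooth representation is a closed $C^1$ manifold with a contact form, and Stokes's theorem shows that the contact volume has no drift.

\subsection*{Organization}
Section 2 sets up the symbolic model. Section 3 proves the comparison with the Green function. Section 4 treats critical exponents and proves Theorem \ref{t:crit}. Section 5 proves Theorem \ref{t:smooth} and derives the remaining results.

\section{A symbolic model for the Poincar\'e series}
In this section we express the weights of the Poincar\'e series through a Gibbs measure on a subshift. Throughout Sections 2--4, $\rho$ and $\varphi$ are as in Theorem \ref{t:crit}, and
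\[
\ell(\ga)=\varphi(\mu(\rho(\ga))).
\]
Constants $c,C>0$ may change from line to line. Unless we say otherwise, they do not depend on $H$.

\subsection*{Coarse additivity and conformal measures}
We have
\begin{equation}\label{e:lip}
c|\ga|-C\le\ell(\ga)\le C|\ga|,\qquad |\ell(f\ga f')-\ell(\ga)|\le C(|f|+|f'|).
\end{equation}
Moreover, if $y$ lies within distance $R$ of a word geodesic from $x$ to $z$, then
\begin{equation}\label{e:add}
|\ell(x^{-1}z)-\ell(x^{-1}y)-\ell(y^{-1}z)|\le C_R;
\end{equation}
see \cite{BPS}.

The Iwasawa cocycle $B$ is determined by $\omega_k(B(\ga,\eta))=\log(\|\rho(\ga)w\|/\|w\|)$, where $w$ spans $\wedge^k\zeta^k(\eta)$. A measure $\lambda$ on $\partial\Ga$ is \emph{$\psi$-conformal} if
\[
\lambda(\ga E)=\int_E e^{-\psi(B(\ga,\eta))}\,d\lambda(\eta)
\]
for all $\ga\in\Ga$ and all Borel sets $E$. Let $\mathcal O_R(x,y)$ be the set of endpoints of geodesic rays from $x$ that meet the $R$-ball around $y$. Let $\partial^2\Ga$ be the space of pairs of distinct boundary points.

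\begin{theorem}[\cite{Sa,CZZ2}]\label{t:ps}
For a positive form $\psi$, a $\psi$-conformal probability measure on $\partial\Ga$ exists if and only if $\delta_{\Ga,\psi}=1$. It is then unique, non-atomic and of full support.

Let $\lambda^+$ and $\lambda^-$ be the $\varphi$-conformal measures of $\rho$ and of its contragredient. For all large $R$ we have $\lambda^+(\mathcal O_R(e,\ga))\asymp_R e^{-\ell(\ga)}$. There is a $\Ga$-invariant ergodic Radon measure $m$ on $\partial^2\Ga$ with positive continuous density with respect to $\lambda^-\otimes\lambda^+$.
\end{theorem}

Let $\mathcal G_R(\ga)\subset\partial^2\Ga$ consist of the endpoints of geodesics that meet the $R$-ball around $e$ and then the $R$-ball around $\ga$. For all large $R$,
\begin{equation}\label{e:shadow}
m(\mathcal G_R(\ga))\asymp_R e^{-\ell(\ga)}.
\end{equation}
Indeed, $\mathcal G_R(\ga)$ lies in a compact set independent of $\ga$, and in $\partial\Ga\times\mathcal O_{R'}(e,\ga)$ for some $R'=R'(R)$. For $|\ga|$ large it contains $\mathcal O_{R_0}(\ga,e)\times\mathcal O_{R_0}(e,\ga)$, where $R_0$ is a fixed radius for which the first factor has $\lambda^-$-measure at least $\frac12$.

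\subsection*{The coding}
We use the following standard description of the flow associated with $\varphi$.

\begin{theorem}[\cite{BCLS1,CLT,Sa}]\label{t:code}
The action of $\Ga$ on $\partial^2\Ga$ lifts to a free, proper, cocompact action on $\widetilde X=\partial^2\Ga\times\R$ that commutes with the translation flow. Flow lines are uniform quasi-geodesics with the given endpoints. Two lines with the same forward (backward) endpoint are forward (backward) asymptotic after a shift of time. The measure $m\otimes dt$ descends to a finite ergodic measure of full support on $X=\Ga\backslash\widetilde X$.

The flow on $X$ is a continuous factor of the suspension of an irreducible subshift of finite type $(\Sigma,\sigma)$ by a positive H\"older function. The factor map is one-to-one over almost every point. It carries $\nu\otimes dt$ to a multiple of the measure on $X$, where $\nu$ is the Gibbs probability measure of a H\"older potential. The images of the flow boxes over the cylinders $[a]$ can be taken arbitrarily small.
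\end{theorem}

Let $\mathcal A$ be the alphabet, and fix a lift $B_a\subset\widetilde X$ of each box. Since the boxes are small, each allowed transition $ab$ determines a unique $g_{ab}\in\Ga$ with $B_a\cap g_{ab}B_b\ne\emptyset$. For $x\in\Sigma$ put
\[
g_n(x)=g_{x_0x_1}\cdots g_{x_{n-1}x_n},\qquad g_0(x)=e .
\]
Almost every flow line passes through a well-defined sequence of boxes $\ga_jB_{a_j}$, $j\in\Z$, with $\ga_{j+1}=\ga_jg_{a_ja_{j+1}}$. We call this sequence its itinerary. The sequence $(\ga_j)$ is a uniform quasi-geodesic. After rescaling $m$,
\begin{equation}\label{e:count}
\nu\{g_n=\ga\}=\int\#\{j:\ga_j=e,\ \ga_{j+n}=\ga\}\,dm .
\end{equation}
For $t\ge0$ define
\[
K_t(\ga)=\sum_{n\ge0}e^{-tn}\,\nu\{g_n=\ga\}.
\]

\begin{lemma}\label{l:K}
There are a finite set $F\subset\Ga$ and a constant $A\ge1$ such that, for $0\le t\le A$ and $\ga\in\Ga$,
\[
K_t(\ga)\le Ce^{-(1+t/A)\ell(\ga)},\qquad
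\sum_{f,f'\in F}K_t(f\ga f')\ge c\,e^{-(1+At)\ell(\ga)}.
\]
\end{lemma}

\begin{proof}
Suppose first that $t=0$. An itinerary visits each element of $\Ga$ a bounded number of times and stays near a geodesic. So \eqref{e:count} gives $K_0(\ga)\le Cm(\mathcal G_R(\ga))$ for a large $R$. Conversely, the itinerary of a pair in $\mathcal G_R(\ga)$ visits $f^{-1}$ and then $\ga f'$, for some $f,f'$ in a fixed ball $F$. By invariance of $m$, it follows that $m(\mathcal G_R(\ga))\le\sum_{f,f'}K_0(f\ga f')$. Now use \eqref{e:shadow}.

If $g_n=\ga$ has positive probability, then $cn-C\le|\ga|\le Cn$. Together with \eqref{e:lip}, this gives the bounds for $t>0$.
\end{proof}

\begin{lemma}\label{l:conn}
The undirected graph on $\Ga\times\mathcal A$ with edges between $(\ga,a)$ and $(\ga g_{ab},b)$ is connected.
\end{lemma}

\begin{proof}
The itinerary of almost every pair $(\xi,\eta)$ lies in one component $\mathcal C(\xi,\eta)$. Choose a point of $X$ with a single preimage, lying strictly between the bottom and the top of a box. By compactness, all preimages of points in a small neighborhood lie in that box. Almost every orbit enters a smaller neighborhood at arbitrarily large positive and negative times. Therefore two typical lines with a common endpoint, being asymptotic, share a box of their itineraries.

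So $\mathcal C$ agrees almost everywhere with a function of $\xi$ alone and with a function of $\eta$ alone. Since $m$ is equivalent to a product measure, $\mathcal C$ is almost everywhere constant. Every vertex occurs in a set of itineraries of positive measure, so there is only one component.
\end{proof}

Homomorphisms $\Ga\to\R$ are Lipschitz. Hence, by Birkhoff's theorem and the Morse lemma,
\begin{equation}\label{e:cent}
\varphi\text{ is centered}\iff\int\chi(g_1)\,d\nu=0\ \text{ for all }\chi\in\operatorname{Hom}(\Ga,\R).
\end{equation}

From now on we use the one-sided shift, keeping the notation $\Sigma$ and $\nu$. By the theory of Gibbs measures \cite{Bo}, there are a continuous function $p>0$ and $\kappa\in(0,1)$ with the following properties. The operator
\[
L\phi(x)=\sum_a p(ax)\phi(ax),
\]
where $a$ runs over the symbols allowed before $x_0$, satisfies $L1=1$ and $\int L\phi\,d\nu=\int\phi\,d\nu$. If $x$ and $y$ agree in their first $k\ge1$ symbols, then
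\begin{equation}\label{e:holder}
|p(ay)-p(ax)|\le C\kappa^k\,p(ax).
\end{equation}
In particular, $L$ is a contraction of $L^2(\nu)$.

\section{Energy estimates and recurrence}
We now compare the kernel $K_t$ with the resolvent of simple random walk. The comparison holds in every orthogonal representation, which is why the constants do not depend on the subgroup.

Let $\pi$ be an orthogonal representation of $\Ga$ on a real Hilbert space $\mathcal H$. For $v,w\in\mathcal H$ and $t>0$ set
\[
\E(v)=\frac1{2|S|}\sum_{s\in S}\|\pi(s)v-v\|^2,\qquad \E_t(v)=\E(v)+t\|v\|^2,
\]
\[
G_t(w)=\sup_{v\ne0}\frac{\ip wv^2}{\E_t(v)},\qquad R_t=\sum_{\ga\in\Ga}K_t(\ga)\pi(\ga).
\]
If $P=|S|^{-1}\sum_s\pi(s)$, then $G_t(w)=\ip{(1+t-P)^{-1}w}{w}$. For fixed $\ga$ we have $\|\pi(\ga)v-v\|\le C_\ga\E(v)^{1/2}$.

\begin{proposition}\label{p:energy}
For $0<t\le A$ and $w,w'\in\mathcal H$,
\begin{equation}\label{e:upper}
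|\ip{w}{R_tw'}|\le C\,G_t(w)^{1/2}G_t(w')^{1/2}.
\end{equation}
If $\varphi$ is centered, then also
\begin{equation}\label{e:lower}
\ip{w}{R_tw}\ge c\,G_t(w).
\end{equation}
The constants do not depend on $\pi$.
\end{proposition}

\begin{proof}
Identify vectors of $\mathcal H$ with constant functions in $L^2(\nu;\mathcal H)$. The isometry $Tu(x)=\pi(g_{x_0x_1})u(\sigma x)$ of this space has adjoint
\[
\mathcal Lu(x)=\sum_ap(ax)\,\pi(g_{ax_0})^{-1}u(ax).
\]
Put $z=e^{-t}$, so that $z\ge e^{-A}$ and $1-z\asymp t$. Define
\[
u=\sum_{n\ge0}z^n\mathcal L^nw,\qquad \bar u=\int u\,d\nu,\qquad Q=\ip w{\bar u}.
\]
The series converges uniformly, so $u$ is continuous, and $u=w+z\mathcal Lu$. Since $T^nv=\pi(g_n)v$ for constant $v$, we have $\bar u=R_t^*w$ and $Q=\ip w{R_tw}$. Pairing the equation for $u$ with $u$ gives
\begin{equation}\label{e:id}
Q=(1-z)\|u\|_2^2+\tfrac z2\|u-Tu\|_2^2 .
\end{equation}

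\medskip
\noindent(i) \emph{Oscillation on cylinders.} Let
\[
D(x)=\max_a\|\pi(g_{ax_0})^{-1}u(ax)-u(x)\|.
\]
As $p$ is bounded below, \eqref{e:id} gives $\|D\|_2^2\le C\|u-Tu\|_2^2\le CQ$. For $k\ge1$, let $O_k(x)$ be the supremum of $\|u(x)-u(y)\|$ over all $y$ that agree with $x$ in the first $k$ symbols. For such $y$ we have $\sum_a(p(ax)-p(ay))=0$, and therefore
\begin{align*}
u(x)-u(y)={}&z\sum_a\bigl(p(ax)-p(ay)\bigr)\bigl(\pi(g_{ax_0})^{-1}u(ax)-u(x)\bigr)\\
&+z\sum_ap(ay)\,\pi(g_{ax_0})^{-1}\bigl(u(ax)-u(ay)\bigr).
\end{align*}
By \eqref{e:holder}, this yields $O_k\le C\kappa^kD+(1+C\kappa^k)LO_{k+1}$, and so
\[
\|O_k\|_2\le C\kappa^k\|D\|_2+(1+C\kappa^k)\|O_{k+1}\|_2 .
\]
Continuity of $u$ implies $\|O_k\|_2\to0$. Iterating, we get $\|O_1\|_2^2\le CQ$.

\medskip
\noindent(ii) \emph{The energy of the mean.} Let $u_a$ be the average of $u$ over $[a]$, so that $\|u(x)-u_{x_0}\|\le O_1(x)$. For $x\in[ab]$,
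\[
\|u_a-\pi(g_{ab})u_b\|\le O_1(x)+\|u(x)-Tu(x)\|+O_1(\sigma x).
\]
Integration over $[ab]$ bounds the left side by $CQ^{1/2}$. Hence the function $(\ga,a)\mapsto\pi(\ga)u_a$ changes by at most $CQ^{1/2}$ across each edge of the graph in Lemma \ref{l:conn}. That graph is connected, so
\[
\|\pi(s)u_a-u_b\|\le CQ^{1/2}\qquad(s\in S\cup\{e\},\ a,b\in\mathcal A).
\]
The vector $\bar u$ is a convex combination of the $u_a$, and $\|\bar u\|\le\|u\|_2$. Using \eqref{e:id} once more, we conclude that
\begin{equation}\label{e:mean}
\E_t(\bar u)+\|u-\bar u\|_2^2\le CQ .
\end{equation}

\medskip
\noindent(iii) \emph{The upper bound.} For any $w'$, \eqref{e:mean} gives
\[
|\ip{\bar u}{w'}|\le G_t(w')^{1/2}\E_t(\bar u)^{1/2}\le C\,G_t(w')^{1/2}Q^{1/2}.
\]
Taking $w'=w$ shows that $Q\le CG_t(w)$, and \eqref{e:upper} follows.

\medskip
\noindent(iv) \emph{The lower bound.} Let $I\subset\R[\Ga]$ be the augmentation ideal, and put
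\[
\beta=\sum_{ab}\nu([ab])\,(1-g_{ab})\in I .
\]
The map $g-1\mapsto[g]$ identifies $I/I^2$ with $H_1(\Ga;\R)$. If $\varphi$ is centered, then \eqref{e:cent} shows that $\beta\in I^2$. So $\beta$ is a finite linear combination of products $(1-g)(1-g')$, and
\begin{equation}\label{e:sector}
|\ip{v'}{\pi(\beta)v}|\le C\,\E(v')^{1/2}\E(v)^{1/2}\qquad(v,v'\in\mathcal H).
\end{equation}
For $v\in\mathcal H$, the equation for $u$ gives
\[
\ip wv=\ip u{v-zTv}=(1-z)\ip{\bar u}v+z\ip{u-\bar u}{v-Tv}+z\ip{\bar u}{\pi(\beta)v}.
\]
We have $\|v-Tv\|_2\le C\E(v)^{1/2}$. By \eqref{e:mean} and \eqref{e:sector}, each of the three terms is at most $CQ^{1/2}\E_t(v)^{1/2}$ in absolute value. Hence $G_t(w)\le CQ$.
\end{proof}

\begin{proposition}\label{p:green}
For all $H<\Ga$ and $0<\e\le1$, we have $\Po_{H,\varphi}(1+\e)\le C\Gr_H(\e)$. If $\varphi$ is centered, then also $\Po_{H,\varphi}(1+\e)\ge c\Gr_H(\e)$.
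\end{proposition}

\begin{proof}
Take $\mathcal H=\ell^2(\Ga/H)$, and let $w$ be the indicator of the coset $H$. Then $G_\e(w)=\Gr_H(\e)$. From the definition of $G_t$,
\[
G_{A\e}(w)\asymp G_\e(w)\asymp G_{\e/A}(w).
\]
Testing with $v=w$ shows that $G_t(w)\ge c$ for $t\le A$. Writing $\ip{\pi(f)w}v=\ip wv+\ip w{\pi(f)^{-1}v-v}$, we deduce that $G_t(\pi(f)w)\le C_fG_t(w)$ for each $f\in\Ga$.

By Lemma \ref{l:K} and \eqref{e:upper}, with $t=\e/A$,
\begin{align*}
\Po_{H,\varphi}(1+\e)&\le C\sum_{f,f'\in F}\sum_{h\in H}K_t(fhf')\\
&=C\sum_{f,f'\in F}\ip{\pi(f)w}{R_t\pi(f')^{-1}w}\le C\Gr_H(\e).
\end{align*}
If $\varphi$ is centered, then Lemma \ref{l:K} and \eqref{e:lower}, with $t=A\e$, give
\[
\Po_{H,\varphi}(1+\e)\ge c\sum_{h\in H}K_t(h)=c\ip w{R_tw}\ge c\Gr_H(\e).\qedhere
\]
\end{proof}

\section{Coamenability and critical exponents}
Proposition \ref{p:green} describes the Poincar\'e series to the right of $1$. To locate its abscissa of convergence we need two further arguments, one for each direction of the amenability criterion.

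\subsection*{A gap for non-coamenable subgroups}
\begin{lemma}\label{l:gap}
If $H$ is not coamenable, then $\delta_{H,\varphi}<1$.
\end{lemma}

\begin{proof}
By Kesten's criterion, there is $b>0$ with $\E(v)\ge b\|v\|^2$ on $\ell^2(\Ga/H)$. So $G_t(v)\le\|v\|^2/b$, and \eqref{e:upper} gives $\|R_t\|\le C/b$. All operators here have nonnegative entries. Letting $t\to0$ and using Lemma \ref{l:K}, we see that
\[
M=\sum_{\ga\in\Ga}e^{-\ell(\ga)}\pi(\ga)
\]
is bounded.

Fix a geodesic word for each $h\in H$. Cutting it after $k$ of its letters gives $\binom{|h|}k$ distinct factorizations $h=h_0\cdots h_k$. By \eqref{e:add}, each satisfies $\sum_i\ell(h_i)\le\ell(h)+C_0k$. Therefore
\[
\sum_{h\in H}\binom{|h|}ke^{-\ell(h)}\le e^{C_0k}\|M\|^{k+1}.
\]
Choose $\tau>0$ with $\tau e^{C_0}\|M\|<1$, multiply by $\tau^k$, and sum over $k\ge0$. This gives $\sum_{h}(1+\tau)^{|h|}e^{-\ell(h)}<\infty$. Since $\ell(h)\le C|h|$, the lemma follows.
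\end{proof}

\subsection*{Averaging over $\Ga/H$}
In \cite[Section 4]{DOT}, a convolution inequality for Poincar\'e series is derived from normality of the subgroup. At the exponent of the ambient group, hyperbolicity alone gives what we need.

\begin{lemma}\label{l:conv}
For $0<a<1$ there is $C_a$ such that, for all $x\in\Ga$,
\[
\sum_{y\in\Ga}e^{-\ell(y)}e^{-a\ell(y^{-1}x)}\le C_a\,e^{-a\ell(x)}.
\]
\end{lemma}

\begin{proof}
Fix a geodesic $[e,x]$. Write $y=wq$, where $w$ is a point of $[e,x]$ nearest to $y$. Then $w$ lies at bounded distance from the geodesics $[e,y]$ and $[y,x]$. By \eqref{e:add},
\[
\ell(y)\ge\ell(w)+\ell(q)-C,\qquad \ell(y^{-1}x)\ge\ell(q^{-1})+\ell(x)-\ell(w)-C .
\]
So the sum is at most
\[
Ce^{-a\ell(x)}\sum_{w\in[e,x]}e^{-(1-a)\ell(w)}\sum_{q\in\Ga}e^{-\ell(q)-a\ell(q^{-1})}.
\]
The sum over $w$ is bounded, by \eqref{e:lip}. By H\"older's inequality, the sum over $q$ is at most $\Po_{\Ga,\varphi}(1+a)<\infty$.
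\end{proof}

\begin{proposition}\label{p:amen}
If $\varphi$ is centered and $H$ is coamenable, then $\delta_{H,\varphi}=1$.
\end{proposition}

\begin{proof}
Otherwise we can choose $a\in(0,1)$ with $a>\delta_{H,\varphi}$. Define
\[
U(xH)=\sum_{h\in H}e^{-a\ell(xh)}<\infty .
\]
By \eqref{e:lip}, for each $y\in\Ga$ the function $b_y(v)=\log U(y^{-1}v)-\log U(v)$ is bounded on $\Ga/H$. Lemma \ref{l:conv} gives
\begin{equation}\label{e:super}
\sum_{y\in\Ga}e^{-\ell(y)+b_y(v)}\le C_a\qquad(v\in\Ga/H).
\end{equation}
Let $\mathfrak m$ be an invariant mean on $\ell^\infty(\Ga/H)$, and put $\chi(y)=\mathfrak m(b_y)$. Since $b_{yy'}(v)=b_{y'}(y^{-1}v)+b_y(v)$, the map $\chi$ is a homomorphism. Apply $\mathfrak m$ to the finite partial sums of \eqref{e:super} and use $e^{\mathfrak m(b_y)}\le\mathfrak m(e^{b_y})$. We obtain
\[
\sum_{y\in\Ga}e^{-\ell(y)+\chi(y)}\le C_a .
\]
On the other hand, \eqref{e:cent} gives $\int\chi(g_n)\,d\nu=0$ for every $n$. By Lemma \ref{l:K} and Jensen's inequality,
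\[
\sum_{y\in\Ga}e^{-\ell(y)+\chi(y)}\ge c\sum_{y\in\Ga}K_0(y)e^{\chi(y)}=c\sum_{n\ge0}\int e^{\chi(g_n)}\,d\nu=\infty .
\]
This is a contradiction.
\end{proof}

\subsection*{Proof of the criterion}
\Criterion*

\begin{proof}
Assume (1). Then (3) follows from Lemma \ref{l:gap} and Proposition \ref{p:amen}, and (4) is Proposition \ref{p:green}. Each of (3) and (4) implies (2), because $\Z$ is amenable and recurrent.

It remains to show that (2) fails when $\varphi$ is not centered. By \eqref{e:cent}, there is a surjection $\chi:\Ga\to\Z$ with $\int\chi(g_1)\,d\nu\ne0$. Let $\operatorname{pr}(\tau)$ be the pressure of $\log p+\tau\chi(g_1)$. Then $\operatorname{pr}(0)=0$ and $\operatorname{pr}'(0)=\int\chi(g_1)\,d\nu$, so $\operatorname{pr}(\tau)<0$ for some $\tau$. Since $\int e^{\tau\chi(g_n)}d\nu\le Ce^{n\operatorname{pr}(\tau)}$, we get
\[
\nu\{|\chi(g_n)|\le R\}\le C_R\,e^{-cn}\qquad(R>0).
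\]
Let $N=\ker\chi$ and $0<\e<1$. If $g_n=fhf'$ with $h\in N$ and $f,f'\in F$, then $|\chi(g_n)|\le R$ for a fixed $R$, and $\ell(h)\le Cn+C$. Lemma \ref{l:K} with $t=0$ now gives
\[
\Po_{N,\varphi}(1-\e)\le C\sum_{n\ge0}e^{C\e n}\,\nu\{|\chi(g_n)|\le R\}.
\]
This is finite for small $\e$, so $\delta_{N,\varphi}<1$.
\end{proof}

\section{Smooth limit sets and vanishing drift}
In this section we show that the criterion applies to Hitchin representations and to convex projective manifolds. We use the classical observation that the volume of a contact form has zero asymptotic cycle, with some care for the low regularity.

\subsection*{The contact structure}
\Smooth*

\begin{proof}
Put $\Lambda=\zeta^1(\partial\Ga)$ and $\Lambda^*=\zeta^1_*(\partial\Ga)$. The form $J=\sum_{i=2}^q(\mu_1-\mu_i)$ is at least $\alpha_1$, so it is positive. Give $\Lambda$ the volume induced by the round metric of projective space. Let $v$ and $w$ be unit vectors spanning $\zeta^1(\eta)$ and $\wedge^q\zeta^q(\eta)$. As $\Lambda$ is tangent to $\mathbb P(\zeta^q(\eta))$, the Jacobian of $\rho(\ga)|_\Lambda$ at $\zeta^1(\eta)$ is
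\[
\|\rho(\ga)w\|\,\|\rho(\ga)v\|^{-q}=e^{-J(B(\ga,\eta))}.
\]
So the volume of $\Lambda$ is $J$-conformal, and the same holds for $\Lambda^*$. By Theorem \ref{t:ps}, $\delta_{\Ga,J}=1$, and $\lambda^+$ and $\lambda^-$ are the normalized volumes of $\Lambda$ and $\Lambda^*$.

Consider
\[
\widetilde Y=\{(v,f)\in\R^d\times(\R^d)^*:[v]\in\Lambda,\ [f]\in\Lambda^*,\ f(v)=1\}/\pm1 .
\]
This is a $C^1$ manifold of dimension $2q-1$. It carries the flow $\psi_t(v,f)=(e^tv,e^{-t}f)$, whose generator we denote by $Z$. By \cite[Section 4]{BCLS1}, the group $\Ga$ acts freely, properly and cocompactly on $\widetilde Y$. The flow line through a point with $[f]=\zeta^1_*(\xi)$ and $[v]=\zeta^1(\eta)$ is a quasi-geodesic from $\xi$ to $\eta$. Let $Y=\Ga\backslash\widetilde Y$.

The forms $\vartheta=f(dv)$ and $\varpi=d\vartheta$ are smooth on the quadric $\{f(v)=1\}$. They are invariant under $\Ga$ and under the flow, and they satisfy $\vartheta(Z)=1$ and $\iota_Z\varpi=0$. On the tangent space of $\widetilde Y$, the kernel of $\vartheta$ is
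\[
\bigl(\zeta^q(\eta)\cap\ker f\bigr)\oplus\bigl(\zeta^q_*(\xi)\cap\ker v\bigr).
\]
Both summands are isotropic for $\varpi$, and $\varpi$ pairs them by evaluation, up to sign. Transversality of the Anosov flags means that $\zeta^q(\eta)$ and $\zeta^q_*(\xi)$ are in perfect duality. Since $f(v)=1$, the two summands are in perfect duality as well. Hence
\[
\mathrm{vol}=\vartheta\wedge\varpi^{q-1}
\]
is a continuous nowhere vanishing form of top degree on $Y$. It orients $Y$ and defines a finite flow-invariant measure. This measure lies in the class of $\lambda^-\otimes\lambda^+\otimes dt$, so it is ergodic by Theorem \ref{t:ps}.

Let $\chi\in\operatorname{Hom}(\Ga,\R)$. Using a partition of unity, choose a $C^1$ function $\phi$ on $\widetilde Y$ with $\phi\circ\ga=\phi+\chi(\ga)$. Then $d\phi$ descends to $Y$. Contracting the identity $d\phi\wedge\mathrm{vol}=0$ with $Z$ gives
\[
(Z\phi)\,\mathrm{vol}=d\phi\wedge\varpi^{q-1}.
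\]
We claim that this form has integral zero over $Y$. Let $(\epsilon_j)$ be a finite $C^1$ partition of unity on $Y$, subordinate to charts that lift to $\widetilde Y$. In its chart, the compactly supported form $\epsilon_j\,d\phi\wedge\vartheta\wedge\varpi^{q-2}$ is the pullback of a smooth form by the $C^1$ map $(v,f,\epsilon_j,\phi)$. Stokes's theorem applies to such pullbacks, as one sees by approximating the map in the $C^1$ topology. Therefore
\[
\int_Y\epsilon_j\,d\phi\wedge\varpi^{q-1}=\int_Yd\epsilon_j\wedge d\phi\wedge\vartheta\wedge\varpi^{q-2}.
\]
Summing over $j$ proves the claim, because $\sum_jd\epsilon_j=0$.

By Birkhoff's theorem, $\phi(\psi_ty)=o(t)$ as $t\to\infty$, for almost every $y$. Along a flow line, $\phi$ differs by a bounded amount from the value of $\chi$ at the nearby orbit points of $\Ga$. So $\chi(\ga_n)=o(n)$ along geodesic rays to $\lambda^+$-almost every point. Thus $J$ is centered.
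\end{proof}

\subsection*{Hitchin representations}
\Amen*
\Green*

\begin{proof}[Proof of Theorems \ref{t:amen} and \ref{t:green}]
Let $\alpha=\alpha_k$, and consider $\wedge^k\rho$. Its first singular value gap is $\alpha_k(\mu(\rho(\ga)))$. Its second gap is the minimum of $\alpha_j(\mu(\rho(\ga)))$ over $j\in\{k-1,k+1\}\cap[1,d-1]$. Hitchin representations are Anosov for all simple roots \cite{La}, so both gaps grow linearly in $|\ga|$.

The limit set of $\wedge^k\rho$ in projective space is a $C^1$ curve tangent to the limit map into $2$-planes \cite[Sections 7 and 9]{PSW}; see also \cite{PS}. The same holds for the contragredient, which is $\wedge^{d-k}\rho$. So $\wedge^k\rho$ is $2$-smooth, and its form $J=2\omega_1-\omega_2$ takes the value $\alpha_k(\mu(\rho(\ga)))$ at $\ga$. Apply Theorems \ref{t:smooth} and \ref{t:crit}. The statement about divergence follows by letting $\e\to0$.
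\end{proof}

\subsection*{Convex projective manifolds}
\Convex*

\begin{proof}
By Benoist \cite{Be}, the group $\Ga$ is hyperbolic, and both $\Omega$ and its dual are strictly convex with $C^1$ boundary. The holonomy is $\{1,n\}$-Anosov, and its limit maps send a boundary point to that point and its tangent hyperplane \cite{GW}. So the holonomy is $n$-smooth, with $J=n\omega_1-\omega_n=n\mu_1+\mu_{n+1}$. Apply Theorems \ref{t:smooth} and \ref{t:crit}.
\end{proof}

\subsection*{Conical limit points}
\Leb*

\begin{proof}
By the proof of Theorem \ref{t:smooth}, the Lebesgue classes of $\Lambda$ and $\Lambda^*$ are those of $\lambda^+$ and $\lambda^-$. If $\Ga/H$ is transient, then $\Po_{H,J}(1)<\infty$. So $\sum_{h\in H}\lambda^+(\mathcal O_R(e,h))<\infty$ for every $R$, and the conical limit set is null by the Borel--Cantelli lemma.

Suppose that $\Ga/H$ is recurrent, so that $\Po_{H,J}(1)=\infty$. We first check that the limit set of $H$ is all of $\partial\Ga$. If not, choose a nonempty open set $O$ whose closure avoids it. The translates $hO$, $h\in H$, have bounded multiplicity. The elements $h^{-1}$ do not accumulate on $\overline O$, so $J(B(h,\eta))=J(\mu(\rho(h)))+O(1)$ for $\eta\in O$. By conformality,
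\[
\Po_{H,J}(1)\le C\sum_{h\in H}\lambda^+(hO)<\infty,
\]
a contradiction.

Thus $H$ is a non-elementary transverse group, its limit set carries the conformal measures $\lambda^\pm$, and its Poincar\'e series diverges at their dimension. Under these hypotheses, the Hopf--Tsuji--Sullivan dichotomy of \cite{CZZ2} states that the conical limit set has full $\lambda^+$-measure and that $H$ acts ergodically for $\lambda^-\otimes\lambda^+$.
\end{proof}

\end{document}
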